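\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Echoes of Shot Noise and the Sharp Lifespan of Optimal\\ Propagation of Chaos under Landau Damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how long the optimal mean-field estimates last for Newtonian particles whose Vlasov limit is Landau damped. The interaction potential has Fourier coefficients proportional to $|k|^{-\gamma}$, and the initial law is a small analytic perturbation of a Penrose-stable equilibrium. For sufficiently regular forces, and for the Coulomb force with a cutoff, marginals converge weakly at rate $N^{-1}$ with a loss $\exp(Ct^{1/\gamma})$. This extends the classical time scale $\log N$ to $(\log N)^\gamma$. The new time scale is sharp for every such solution with a nonzero field. Before time $C(\log N)^\gamma$, the two-particle marginal moves to distance at least $N^{-1/2}$ from the tensorized law, up to logarithms and a cutoff factor. For the exact Coulomb force in any dimension, the expected scaling of the first three cumulants fails before time $C(\log N)^2$. The cause is an echo cascade: the damped wave amplifies the shot noise of the particles long after its own field has disappeared. We detect it by constructing growing solutions of the dual linearized equation.
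\end{abstract}

\tableofcontents

\section{Introduction}

Let $\mathbb T^d=(\R/2\pi\mathbb Z)^d$ carry its normalized measure, and let $\D=\mathbb T^d\times\R^d$. We study $N$ particles $Z_i=(X_i,V_i)\in\D$ that follow Newton's equations
\begin{equation}\label{newton}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j\ne i}K_R(X_i-X_j),
\end{equation}
with
\[
K_R(x)=-i\sum_{0<|k|\le R}k\,w_k\,e^{ik\cdot x},\qquad w_k=c_0|k|^{-\gamma},\qquad \gamma\ge2,\quad c_0\in\R\setminus\{0\}.
\]
The exact force $K=K_\infty$ is odd and integrable, and we set $K(0)=0$. The case $\gamma=2$ is the Coulomb or gravitational force. We allow any $R\in[(\log N)^2,\infty]$ and put
\[
\M=\sum_{0<|k|\le R}|k|^{3-\gamma}.
\]
If $\gamma>d+3$, then $\M$ is a finite constant for the exact force. For the Coulomb force with a cutoff, $\M\simeq R^{d+1}$.

The initial states are independent with law $f^0$, and $F_{N,m}(t)$ denotes the law of $m$ particles at time $t$. The limiting density solves the Vlasov equation
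\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho=\int f\,dv,\qquad f|_{t=0}=f^0 .
\end{equation}
We write $\bar Z(t;s,z)=(\bar X,\bar V)(t;s,z)$ for its characteristic flow, and $\bar Z_i(t)=\bar Z(t;0,Z_i(0))$. Fourier transforms are $\hat g(k,\xi)=\int e^{-ik\cdot x-i\xi\cdot v}g$, and $\langle t\rangle=1+t$.

The classical estimates for \eqref{newton} lose a factor $e^{Ct}$, so they say nothing after time $\log N$. Landau damping is the most favorable setting in which to improve them. The field then decays exponentially and the characteristics become free. We make the following assumptions, for some $\lambda>0$ and $\eps\ge0$.
\begin{enumerate}
\item[(H1)] $M(v)$ is a probability density, holomorphic for $|\operatorname{Im}v|<\lambda$, with $\sup_{|y|<\lambda}\int|M(v+iy)|\,dv<\infty$. It satisfies the Penrose condition
\[
\inf_{k\ne0}\ \inf_{\operatorname{Re}\omega\ge0}\Big|1+w_k|k|^2\int_0^\infty t\,\hat M(kt)\,e^{-\omega t}\,dt\Big|>0 .
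\]
\item[(H2)] $f^0$ is a probability density, holomorphic for $|\operatorname{Im}z|<\lambda$, and
\[
\sup_{|y|<\lambda}\int_\D|(f^0-M)(z+iy)|\,dz\le\eps,\qquad
|\hat\rho_k(t)|\le\eps\, e^{-\lambda|k|\langle t\rangle}\quad(k\ne0,\ t\ge0).
\]
\end{enumerate}
The bound on $\hat\rho_k$ is the conclusion of the nonlinear Landau damping theorem \cite{MV}, \cite[Theorem 1]{BMM}. For example, let $M$ be a Maxwellian and $c_0>0$. Then every $f^0$ that is close enough to $M$ in a weighted analytic norm satisfies (H2), with $\eps$ proportional to the distance. This includes Landau's datum $M(v)(1+a\cos x_1)$ for small $a$. Our proofs use only (H1) and (H2).

The first result extends the optimal rates beyond time $\log N$.

\begin{theorem}\label{thm:upper}
There are $\eps_0>0$ and $C$, depending only on $d,\gamma,c_0,\lambda,M$, with the following property. Assume \textup{(H1)}, \textup{(H2)} with $\eps\le\eps_0$, and $\M<\infty$. Set
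\[
\Lambda(t)=\M\,\langle t\rangle\exp\big((\eps t)^{1/\gamma}\big).
\]
Then, for all $N\ge3$ and $t\ge0$,
\begin{equation}\label{up1}
\E\max_i|Z_i(t)-\bar Z_i(t)|^2\le \frac{C\Lambda(t)^C}{N}.
\end{equation}
Moreover, for $m\le N$ and $\|\psi_1\|_{C^2},\dots,\|\psi_m\|_{C^2}\le1$,
\begin{equation}\label{up2}
\Big|\int_{\D^m}\psi_1\otimes\dots\otimes\psi_m\,\big(F_{N,m}(t)-f(t)^{\otimes m}\big)\Big|\le\frac{C_m\Lambda(t)^C}{N}.
\end{equation}
\end{theorem}

When $\M=N^{o(1)}$, the rate is thus $N^{-1+o(1)}$ for $t\ll(\log N)^\gamma$. When $\eps=0$ and $\M$ is bounded, the estimates remain useful up to a power of $N$. One might expect the same for small $\eps>0$, since the wave is damped. Our main result shows that this never happens unless the field vanishes identically.

\begin{theorem}\label{thm:lower}
Assume \textup{(H1)}, \textup{(H2)} with $\eps\le\eps_0$, and $E\not\equiv0$. There is a constant $C_f$ such that the following holds, with $T_N=C_f(\log N)^\gamma$. If $N$ is large and $\M\le N^{1/4}$, then both
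\[
\sup_{t\le T_N}\big\|F_{N,2}(t)-f(t)^{\otimes2}\big\|_{L^1}
\qquad\text{and}\qquad
\sup_{t\le T_N}\E|V_1(t)-\bar V_1(t)|^2
\]
are at least $\M^{-1}(\log N)^{-C_f}N^{-1/2}$.
\end{theorem}

\begin{remark}
Take $\gamma>d+3$, $R=\infty$, and $t_1=A\log N$ with $A$ large. After $t_1$, the Vlasov field changes velocities by less than $1/N$. By Theorem~\ref{thm:upper}, $\E|V_1-\bar V_1|^2\le N^{-1+o(1)}$ on $[0,t_1]$. Theorem~\ref{thm:lower} therefore gives some $t\in[t_1,T_N]$ with
\[
\E|V_1(t)-V_1(t_1)|^2\ge N^{-1/2-o(1)} .
\]
Lenard--Balescu theory predicts a value of order $(t-t_1)/N=N^{-1+o(1)}$. That prediction is therefore unstable under arbitrarily small analytic perturbations of a stable equilibrium.
\end{remark}

For singular forces without cutoff, we state the breakdown in terms of the direct cumulants of \cite{KJ}. Define
\[
\mathcal C_{N,m}=\sum_{\sigma\subset\{1,\dots,m\}}(-1)^{m-|\sigma|}F_{N,|\sigma|}(z_\sigma)\prod_{j\notin\sigma}f(z_j).
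\]
In the notation of \cite{KJ}, this is $\kappa_{N,m}f^{\otimes m}$. We measure it in the norm
\[
\|\mathcal C_{N,m}\|_*=\int_{\D^m}\Big(1+\sum_{i<j}|K(x_i-x_j)|\Big)\,d|\mathcal C_{N,m}|,
\]
which is equivalent to total variation when $K$ is bounded.

\begin{theorem}\label{thm:coulomb}
Let $d\ge1$, $\gamma\ge2$ and $R=\infty$. Assume \textup{(H1)}, \textup{(H2)} with $\eps\le\eps_0$, and $E\not\equiv0$. Let $(Z_i)$ be any exchangeable process with absolutely continuous paths that solves \eqref{newton} and has initial law $(f^0)^{\otimes N}$. For large $N$,
\[
\sup_{t\le C_f(\log N)^\gamma}\Big(\|\mathcal C_{N,1}(t)\|_*+\|\mathcal C_{N,2}(t)\|_*+N\|\mathcal C_{N,3}(t)\|_*\Big)\ge(\log N)^{-C_f}.
\]
\end{theorem}

This applies to point charges in three dimensions. Suppose the first two cumulants vanish at some polynomial rate up to time $C_f(\log N)^2$. Then the third reaches size $N^{-1-o(1)}$. The short-time bound of \cite{KJ} for regular forces is $N^{-3/2}$, and Bogolyubov's scaling is $N^{-2}$.

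\begin{remark}
Theorem~\ref{thm:lower} shows that the optimal rate is lost by a power of $N$. It does not show that the error becomes of order one. Theorem~\ref{thm:coulomb} has no matching upper bound here, and we do not derive the three-dimensional Vlasov--Poisson equation without cutoff.
\end{remark}

The estimates with loss $e^{Ct}$ go back to Braun and Hepp \cite{BH} and Dobrushin \cite{Dob}. Duerinckx \cite{Due} obtained the optimal size of all correlation functions for smooth forces, with the same loss. He singled out their extension to long times as a major open problem on the way to the Lenard--Balescu equation. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} treats singular forces, and it now reaches the planar Coulomb force \cite{DJ}. With that method, Khoury and Jabin \cite{KJ} proved the rate $N^{-1}$ for marginals and the bounds $N^{-m/2}$ for direct cumulants on a short time interval. They ask about longer times. Our results determine how long these scalings can last in the Landau damping regime.

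Earlier results on long times concern stationary states. Caglioti and Rousset \cite{CR} reach polynomial times near a class of stable homogeneous states. Duerinckx and Saint-Raymond \cite{DSR} justify the Lenard--Balescu correction near the Gibbs state for $t\sim N^r$, $r<1/18$, and identify plasma echoes as an obstacle to going further. Han-Kwan and Nguyen \cite{HKN} show that the mean-field approximation can fail at time $\log N$ near linearly unstable equilibria. Villani \cite{Vil} discusses the mismatch between the time scales of the mean-field limit and of Landau damping. To our knowledge, neither validity beyond $\log N$ nor breakdown at a polylogarithmic time was known for damped waves.

The mechanism is the plasma echo \cite{GOM}. A damped wave leaves a ripple in phase space whose velocity gradient grows like $\eps t$. The ripple transfers a density fluctuation from mode $k$ to a neighboring lower mode, with a gain of order $\eps t|k|^{-\gamma}$. About $(\eps t)^{1/\gamma}$ modes have gain larger than one, which explains the exponent. Such cascades were analyzed for the Vlasov equation by Mouhot and Villani \cite{MV} and by Bedrossian, Masmoudi and Mouhot \cite{BMM}. Growing chains on specially chosen backgrounds were constructed by Bedrossian \cite{Bed} and Zillinger \cite{Zil}. For analytic data the cascade is harmless, because the high frequencies that feed it are exponentially small. The empirical measure, however, has amplitude $N^{-1/2}$ at all these frequencies.

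Two ideas turn this picture into a proof. First, the output of a dual echo chain is a polynomial in its carrier frequency. Chebyshev's extremal inequality then gives growth on \emph{every} background with a nonzero field, without any sign condition. Second, following the duality principle of \cite{BDJ}, we test the particle system against this one observable. It has a fluctuation of size $N^{-1/2}$ at time zero and vanishes at time $T_N$. Only the quadratic term of the equation can account for the difference, so that term must be large.

\section{Dual Observables and Mean-Field Reformulation}

From now on $\eps\le\eps_0$ is small. Constants $c,C>0$ may change from line to line. They depend on $f$ only in Sections~\ref{sec:chain} and~\ref{sec:lower}. Mode indices $k,l$ are nonzero, and $e_k(x)=e^{ik\cdot x}$.

Let $\mu_N$ and $\bar\mu_N$ be the empirical measures of $(Z_i)$ and $(\bar Z_i)$. Set
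\[
\nu_t=\mu_N(t)-f(t),\qquad u_k(t)=\langle e_{-k},\nu_t\rangle,\qquad
\V_N(t)=\sup_{\|\psi\|_{C^1}\le1}\E|\langle\psi,\nu_t\rangle|^2 .
\]
Note that $|u_k|\le2$. The force on a particle is $E+\delta E$, where
\begin{equation}\label{dE}
\delta E=K_R*\nu+E_R,\qquad K_R*\nu=-i\sum_{|l|\le R}l\,w_l\,u_l\,e_l,\qquad E_R=(K_R-K)*\rho .
\end{equation}
By (H2) and $R\ge(\log N)^2$, we have $\|E_R\|_\infty\le CN^{-2}$.

Put $\psi_{t,s}=\psi\circ\bar Z(t;s,\cdot)$. Differentiating $\psi_{t,s}(Z_i(s))$ in $s$ gives
\begin{equation}\label{duhamel}
\langle\psi,\nu_t\rangle=\langle\psi,\bar\mu_N(t)-f(t)\rangle+\int_0^t\big\langle\delta E(s)\cdot\nabla_v\psi_{t,s},\,f(s)+\nu_s\big\rangle\,ds .
\end{equation}
For $\psi=e_{-k}$, write $\chi_{k,t,s}=e^{-ik\cdot\bar X(t;s,\cdot)}$. The linear part of \eqref{duhamel} is then governed by the kernel
\begin{equation}\label{kernel}
\Gamma_{kl}(t,s)=-i\,w_l\int_\D e_l\;l\cdot\nabla_v\chi_{k,t,s}\;f(s),\qquad 0\le s\le t .
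\end{equation}
We compare it with the kernels generated by a freely transported profile $g$,
\[
\Gamma^g_{kl}(t,s)=-w_l\,(k\cdot l)\,(t-s)\,\hat g(k-l,kt-ls).
\]
Let $g_t(x,v)=f(t,x+tv,v)$, and regard $M$ as a function on $\D$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:flow}
There is $\lambda_1>0$ such that the following hold.
\begin{enumerate}
\item[(a)] The first and second derivatives of $\bar Z(t;s,\cdot)$ are bounded by $C\langle t\rangle^C$.
\item[(b)] There are functions $X_\infty,V_\infty$ on $\D$ with
\[
|\bar X(t;0,\cdot)-X_\infty-tV_\infty|+|\bar V(t;0,\cdot)-V_\infty|\le Ce^{-ct}.
\]
Let $g_\infty$ be the law of $(X_\infty,V_\infty)$ under $f^0$. Then $\hat g_t\to\hat g_\infty$ pointwise, and
\[
|\hat g_t(k,\xi)-\hat M(k,\xi)|\le C\eps\, e^{-\lambda_1(|k|+|\xi|)}\qquad\text{for all }k\in\mathbb Z^d,\ \xi\in\R^d,\ 0\le t\le\infty .
\]
\item[(c)] With $B_{kl}(t,s)=|l|^{1-\gamma}|k|\,(t-s)\,e^{-\lambda_1(|k-l|+|kt-ls|)}$,
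\[
|\Gamma_{kl}|\le CB_{kl},\qquad|\Gamma_{kl}-\Gamma^M_{kl}|\le C\eps B_{kl},\qquad|\Gamma_{kl}-\Gamma^{g_\infty}_{kl}|\le Ce^{-cs}B_{kl}.
\]
\end{enumerate}
\end{lemma}

The kernel $\Gamma^M$ is diagonal in $k$. It acts by convolution with $\kappa_k(t)=-w_k|k|^2t\,\hat M(kt)$. Its resolvent kernel, defined by $\varrho_k=\kappa_k+\kappa_k*\varrho_k$, satisfies
\begin{equation}\label{resolvent}
\sup_k\|\varrho_k\|_{L^1(\R_+)}<\infty .
\end{equation}
For large $k$ this follows from $\|\kappa_k\|_{L^1}\le C|k|^{-\gamma}$. For each of the remaining modes it follows from (H1) and the Paley--Wiener theorem for Volterra equations.

We now introduce the dual observables. Let $h=(h_k)$ be a finite family of bounded functions on $[0,T]$, and write $\|h\|_1=\sum_k\int|h_k|$. Define
\begin{equation}\label{phi}
\phi_s=\sum_k\int_s^Th_k(t)\,\chi_{k,t,s}\,dt,\qquad
r=h-\Gamma^\top h,\qquad(\Gamma^\top h)_l(s)=\sum_k\int_s^Th_k(t)\,\Gamma_{kl}(t,s)\,dt .
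\end{equation}
The function $\phi$ solves the backward linearized Vlasov equation up to the residual $r$, and $\phi_T=0$. Assume that $h_k=0$ for $|k|>R$. Differentiating along the trajectories and using \eqref{dE} and \eqref{kernel}, we obtain
\begin{equation}\label{dual}
\frac d{ds}\langle\phi_s,\nu_s\rangle=\mathcal Q_s-\sum_{|l|\le R}r_l(s)\,u_l(s)+\langle E_R\cdot\nabla_v\phi_s,\mu_N\rangle,
\qquad
\mathcal Q_s=\big\langle(K_R*\nu_s)\cdot\nabla_v\phi_s,\nu_s\big\rangle .
\end{equation}

\section{Quantitative Estimates for the Echo Kernel}

\subsection{An Upper Bound on the Cascade}

The first estimate uses a time weight in the manner of \cite{MV,BMM}. The data here have no decay in $k$ or in time.

\begin{proposition}\label{prop:volterra}
Let $(u_k)_{|k|\le R}$ be a bounded random solution of
\[
u_k(t)=\sigma_k(t)+\sum_{|l|\le R}\int_0^t\Gamma_{kl}(t,s)\,u_l(s)\,ds .
\]
For a random time $\tau$ and $p\ge1$, put $\|u\|_{p,t}=\sup_{s\le t}\sup_k|k|^{-2}\|u_k(s)\one_{s\le\tau}\|_{L^p(\mathbb P)}$. Then
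\[
\|u\|_{p,t}\le C\exp\big(C(\eps t)^{1/\gamma}\big)\,\|\sigma\|_{p,t}.
\]
\end{proposition}

\begin{proof}
Let $\omega(t)=\exp(A(\eps t)^{1/\gamma})$. We claim that
\begin{equation}\label{schur}
\eps\sum_l\frac{|l|^2}{|k|^2}\int_0^tB_{kl}(t,s)\frac{\omega(s)}{\omega(t)}\,ds\le C(\eps+A^{-\gamma}).
\end{equation}
We use the three bounds
\[
|l|\le|k|(1+|k-l|),\qquad|k|(t-s)\le|kt-ls|+t|k-l|,\qquad\int_\R e^{-\lambda_1|kt-ls|/2}\,ds\le\frac C{|l|}.
\]
The term $|kt-ls|$ in the second bound contributes at most $C\eps$.

The term $t|k-l|$ occurs only for $l\ne k$, and then $|kt-ls|\ge t-|l|(t-s)$. On the set where $t-s\le t/(2|l|)$, we have $|kt-ls|\ge t/2$. This set contributes at most $C\eps t e^{-\lambda_1t/4}\le C\eps$. On its complement, concavity gives $t^{1/\gamma}-s^{1/\gamma}\ge t^{1/\gamma}/(2\gamma|l|)$. Its contribution is at most
\[
C\sup_l\ \eps t\,|l|^{-\gamma}\exp\Big(-\frac{A(\eps t)^{1/\gamma}}{2\gamma|l|}\Big)\le CA^{-\gamma}.
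\]
This proves \eqref{schur}.

Now invert the diagonal part $\Gamma^M$ using \eqref{resolvent}, and bound $\Gamma-\Gamma^M$ by $C\eps B$. All kernels are causal, so the resulting inequality survives multiplication by $\one_{t\le\tau}$. Take $L^p(\mathbb P)$ norms and use the increasing weight $\omega$. For $A$ large and $\eps_0$ small, \eqref{schur} allows us to absorb the term with $B$.
\end{proof}

\subsection{The Scattering Profile Remembers the Wave}

A cascade needs a nontrivial ripple along some lattice direction. Every damped wave leaves one.

\begin{lemma}\label{lem:ripple}
If $E\not\equiv0$, then $\hat g_\infty(k,k\tau)\ne0$ for some $k\ne0$ and $\tau\ge0$.
\end{lemma}

\begin{proof}
Equation \eqref{vlasov} reads
\[
\partial_t\hat g_t(k,\xi)=-\sum_lw_l\;l\cdot(\xi-kt)\,\hat\rho_l(t)\,\hat g_t(k-l,\xi-lt),
\]
and $\hat\rho_k(t)=\hat g_t(k,kt)$. Suppose that the conclusion fails. Take $\xi=k\tau$ and integrate over $t\in[\tau,\infty)$. This gives
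\[
\hat\rho_k(\tau)-\int_0^\infty\overline{\kappa_k(s)}\,\hat\rho_k(\tau+s)\,ds
=-\sum_lw_l\,(k\cdot l)\int_\tau^\infty(t-\tau)\,\hat\rho_l(t)\,(\hat g_t-\hat M)(k-l,k\tau-lt)\,dt .
\]
Let $\|\rho\|=\sup_{k\ne0,\,t\ge0}e^{\lambda t}|\hat\rho_k(t)|$, which is finite by (H2). By \eqref{resolvent}, the operator on the left has a bounded inverse in this norm. By Lemma~\ref{lem:flow}(b) and the bound $(t-\tau)e^{-\lambda(t-\tau)}\le C$, the right side has norm at most
\[
C\eps\|\rho\|\sup_k\sum_l|k|\,|l|^{-\gamma}e^{-\lambda_1|k-l|}\le C\eps\|\rho\| .
\]
Hence $\|\rho\|=0$ if $\eps_0$ is small, and so $E\equiv0$.
\end{proof}

\subsection{Construction of a Dual Echo Chain}\label{sec:chain}

The following proposition is the core of the paper.

\begin{proposition}\label{prop:chain}
Assume that $E\not\equiv0$. For every large integer $n$, there are $T\le Cn^\gamma$ and a family $h$ on $[0,T]$, supported in $|k|\le Cn\log n$, such that the functions in \eqref{phi} satisfy
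\[
\sup_{s\le T}\|\phi_s\|_{C^2}\le n^C,\qquad\|r\|_1\le Ce^{-2n},\qquad\operatorname{Var}_{f^0}(\phi_0)\ge c .
\]
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: Reduction to a lattice line.}
By Lemma~\ref{lem:ripple}, there is a primitive vector $\e\in\mathbb Z^d$ such that $\hat G_m(\xi):=\hat g_\infty(m\e,\xi\e)$ is not identically zero for some $m\ge1$. Let $m_0$ be the least such $m$. Under $f^0$, the pair $(y,u)=(\e\cdot X_\infty,\e\cdot V_\infty)\in\mathbb T\times\R$ has the density
\[
G(y,u)=\sum_{m\in\mathbb Z}G_m(u)e^{imy},\qquad G_m(u)=\frac1{2\pi}\int\hat G_m(\xi)e^{i\xi u}\,d\xi .
\]
The functions $G_m$ are real analytic, and $G_{-m}=\overline{G_m}$.

Let $M_\e$ be the density of $\e\cdot v$ under $M$. Lemma~\ref{lem:flow}(b) gives $\|G-M_\e\|_\infty\le C\eps/|\e|$. On the other hand, $\max M_\e\ge c/|\e|$, since $M$ gives mass at least $1/2$ to a fixed ball. These two constants do not depend on $f$ or $\e$. So, for small $\eps_0$, there is an open set of $u$ on which $G(\cdot,u)>0$ everywhere. Since $G_{m_0}$ is analytic and nonzero, we can fix a compact interval $I$ of positive length with
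\begin{equation}\label{I}
G\ge c\quad\text{on }\mathbb T\times I,\qquad|G_{-m_0}|\ge c\quad\text{on }I .
\end{equation}
With $b_q=w_{q\e}|\e|^2$, the limiting kernel on this line is
\begin{equation}\label{line}
\Gamma^{g_\infty}_{p\e,q\e}(t,s)=-b_q\,pq\,(t-s)\,\hat G_{p-q}(pt-qs).
\end{equation}

\medskip\noindent\textbf{Step 2: The recursion and its upper bound.}
For $A(u)=\int a(\zeta)e^{-i\zeta u}d\zeta$ and $\sigma\in[1,2]$, set
\[
[A]_\sigma=\int e^{\sigma|\zeta|^{2/3}}|a(\zeta)|\,d\zeta .
\]
These are algebra norms, and
\[
[A']_{\sigma-\delta}\le C\delta^{-3/2}[A]_\sigma,\qquad[G_m]_2+[G_m']_2\le Ce^{-\lambda_1|m|}.
\]
Fix a nonzero $A_*\in C_c^\infty(I)$ with $[A_*]_2<\infty$. A bump function of Gevrey order $4/3$ will do. Let $L\ge1$ be a large constant, to be chosen in Step~3, and take
\[
Q=\lfloor n\log n\rfloor,\qquad\eta\in[Ln^{\gamma+1},2Ln^{\gamma+1}].
\]
For $q\ge n$, put $D_q(u)=1+b_q\int_0^\infty\xi\,\hat G_0(\xi)e^{i\xi u}d\xi$. Then $[D_q-1]_2\le1/2$ when $n$ is large. Define $A_n=A_*$ and, for $n<q\le Q$,
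\begin{equation}\label{rec}
q\,D_qA_q=-2\pi b_q\sum_{n\le p<q}\Big((q-p)\,G_{p-q}\,(\eta A_p+iA_p')-ip\,G_{p-q}'A_p\Big).
\end{equation}
Every $A_q$ is supported in $I$.

Let $\sigma_q=2-q/Q$. Since $Q^{3/2}\le\eta$, the recursion gives
\[
[A_q]_{\sigma_q}\le\frac{C\eta}{q^{\gamma+1}}\sum_{n\le p<q}(q-p)\,e^{-\lambda_1(q-p)}\,[A_p]_{\sigma_p}.
\]
Thus $\max_{p\le q}e^{\lambda_1(p-n)/2}[A_p]_{\sigma_p}$ grows by a factor at most $\max(1,C\eta q^{-\gamma-1})$ at step $q$. For $x>0$ we have $\prod_{q\ge1}\max(1,x/q)\le e^x$. Applying this with $x=(C\eta)^{1/(\gamma+1)}$ yields
\begin{equation}\label{decay}
[A_q]_1\le e^{C_Ln-\lambda_1q/2},\qquad n\le q\le Q .
\end{equation}

\medskip\noindent\textbf{Step 3: Growth for some carrier frequency.}
Recall that $G_{-m}=0$ for $0<m<m_0$. By induction, $A_q$ is a polynomial in $\eta$ of degree at most $\lfloor(q-n)/m_0\rfloor$. Let $q_j=n+jm_0$, and note that $q_n\le Q$ for large $n$. In \eqref{rec} with $q=q_j$, only the term $p=q_{j-1}$ contributes to the coefficient of $\eta^j$. The coefficient of $\eta^n$ in $A_{q_n}$ is therefore
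\[
P=A_*\prod_{j=1}^n\frac{-2\pi\,m_0\,b_{q_j}\,G_{-m_0}}{q_j\,D_{q_j}} .
\]
By \eqref{I}, $\|P\|_{L^2}\ge(cn^{-\gamma-1})^n\|A_*\|_{L^2}$, where $c$ does not depend on $L$ or $n$.

Chebyshev's inequality states that a monic polynomial of degree $n\ge1$ has supremum at least $2(\ell/4)^n$ on an interval of length $\ell$. We apply it to $\eta\mapsto\operatorname{Re}\langle A_{q_n},P\rangle_{L^2}/\|P\|_{L^2}^2$. This gives an $\eta\in[Ln^{\gamma+1},2Ln^{\gamma+1}]$ with
\[
\|A_{q_n}\|_{L^2}\ge(cL/4)^n\|A_*\|_{L^2}.
\]
Fix $L$ so that $cL/4\ge e^2$, and fix this $\eta$. Then
\begin{equation}\label{S}
S:=\Big(\sum_{q=n}^Q\|A_q\|_{L^2}^2\Big)^{1/2}\ge c\,e^{2n}.
\end{equation}

\medskip\noindent\textbf{Step 4: The observable and its residual.}
Write $A_p(u)=\int a_p(\zeta)e^{-i\zeta u}d\zeta$. Put $\Delta=\eta/(4Q)$ and $T=2\eta/n\le4Ln^\gamma$, and let
\[
\Sigma=\{(p\e,t):\ n\le p\le Q,\ |pt-\eta|\le\Delta\}.
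\]
Define $h_{p\e}(t)=S^{-1}p\,a_p(pt-\eta)$ on $\Sigma$, and $h=0$ elsewhere. On $\Sigma$ we have $2\Delta\le t\le T$. Since $\gamma\ge2$,
\begin{equation}\label{Delta}
\Delta^{2/3}\ge c\,(n^\gamma/\log n)^{2/3}\ge n\log n\qquad\text{for large }n .
\end{equation}
By the Cauchy--Schwarz inequality and Plancherel's theorem, $\|h\|_1\le(Q\Delta)^{1/2}\le n^C$. Lemma~\ref{lem:flow}(a) then gives $\|\phi_s\|_{C^2}\le n^C$.

Call a quantity \emph{negligible} if it is at most $e^{-cn\log n}$ for large $n$. A negligible quantity stays negligible after multiplication by $n^Ce^{C_Ln}$. In view of \eqref{S}, it suffices to prove $\|Sr\|_1\le C$.

First consider $(q\e,s)\in\Sigma$. Write $\zeta=pt-\eta$ and $\zeta'=qs-\eta$, so that
\[
pq\,(t-s)=(q-p)\eta+q\zeta-p\zeta' .
\]
We have $|q\zeta-p\zeta'|\le\eta/2$ on the support of $h$. The causality condition $t>s$ therefore always holds for $p<q$ and never holds for $p>q$. For $p=q$ it means $\zeta>\zeta'$.

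Because $s\ge2\Delta$, Lemma~\ref{lem:flow}(c) lets us replace $\Gamma$ by \eqref{line} with a negligible error. By \eqref{decay} and \eqref{Delta}, we may then drop the restriction $|\zeta|\le\Delta$ with a negligible error. After these changes, $S(\Gamma^\top h)_{q\e}(s)$ becomes
\begin{align*}
&-q\,b_q\int_{\zeta>\zeta'}(\zeta-\zeta')\,\hat G_0(\zeta-\zeta')\,a_q(\zeta)\,d\zeta\\
&\qquad-b_q\sum_{n\le p<q}\int\big((q-p)\eta+q\zeta-p\zeta'\big)\,\hat G_{p-q}(\zeta-\zeta')\,a_p(\zeta)\,d\zeta .
\end{align*}
Integrate this expression against $e^{-i\zeta'u}d\zeta'$. The first line gives $-q(D_q-1)A_q$, and the second gives the right side of \eqref{rec}. For $q>n$ the total is $qA_q$, so the expression equals $q\,a_q(\zeta')=Sh_{q\e}(s)$. For $q=n$ the sum is empty, and the remaining residual has $L^1$ norm at most $[D_nA_*]_1\le C$.

Next consider $(l,s)\notin\Sigma$, where $r=-\Gamma^\top h$. Let $(k,t)=(p\e,t)\in\Sigma$ with $t\ge s$. We claim that at least one of the following holds:
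\begin{equation}\label{alt}
p\ge Q/2,\qquad|k-l|\ge Q/4,\qquad|pt-\eta|\ge\Delta/2,\qquad|kt-ls|\ge c\Delta .
\end{equation}
Suppose that the first three fail. Then $|l|\le Q|\e|$, and there are three cases.
\begin{itemize}
\item The vector $l$ is not parallel to $\e$. Then its distance to $\R\e$ is at least $1/|\e|$. If $s\ge\Delta$, this gives $|kt-ls|\ge\Delta/|\e|$. If $s\le\Delta$, then $|kt-ls|\ge|k|t-|l|s\ge\eta/4$.
\item $l=q\e$ with $q<n$. Then $pt-qs\ge t\ge2\Delta$.
\item $l=q\e$ with $q\ge n$. Then $q<Q$, so $|qs-\eta|>\Delta$ and $|pt-qs|\ge\Delta/2$.
\end{itemize}
This proves the claim. Now use $|\Gamma|\le CB$. The second and fourth alternatives in \eqref{alt} give a negligible factor through the exponential in $B$. The first and third give one through \eqref{decay} and \eqref{Delta}. The remaining sums and integrals are bounded by $n^Ce^{C_Ln}$. So this part of $Sr$ is negligible in $L^1$, and $\|Sr\|_1\le C$.

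\medskip\noindent\textbf{Step 5: The initial variance.}
By Lemma~\ref{lem:flow}(b), \eqref{decay} and \eqref{Delta}, the function $\phi_0$ differs uniformly by a negligible amount from
\[
\Phi(y,u)=S^{-1}e^{-i\eta u}\sum_{p=n}^QA_p(u)\,e^{-ipy},\qquad(y,u)=(\e\cdot X_\infty,\e\cdot V_\infty).
\]
For any constant $a\in\mathbb C$, \eqref{I} and orthogonality in $y$ give
\[
\int|\Phi-a|^2\,G\ge c\int_{\mathbb T\times I}|\Phi-a|^2\ge c\,S^{-2}\sum_p\|A_p\|_{L^2}^2=c .
\]
Hence $\operatorname{Var}_{f^0}(\phi_0)\ge c$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}

\begin{proof}
Lift the positions to $\R^d$ and let $\delta(t)=\max_i|Z_i(t)-\bar Z_i(t)|$. Differentiating $\bar Z(t;s,Z_i(s))$ in $s$ and using Lemma~\ref{lem:flow}(a), we get
\begin{equation}\label{alek}
\delta(t)\le C\langle t\rangle^C\int_0^t\|\delta E(s)\|_\infty\,ds .
\end{equation}
In particular, $\delta(t)\le C\Lambda(t)^C$ deterministically. Fix a small $c_1>0$. If $\Lambda(t)>N^{c_1}$, both assertions hold trivially after enlarging $C$. We therefore assume that $\Lambda(t)\le N^{c_1}$.

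By \eqref{duhamel}, $u$ solves the equation of Proposition~\ref{prop:volterra} with $\sigma=u^0+\mathcal N$. Here $u_k^0=\langle e_{-k},\bar\mu_N-f\rangle$ and
\[
\mathcal N_k(t)=-i\sum_{|l|\le R}w_l\int_0^tu_l(s)\,\big\langle e_l\,l\cdot\nabla_v\chi_{k,t,s},\nu_s\big\rangle\,ds+\int_0^t\big\langle E_R\cdot\nabla_v\chi_{k,t,s},\mu_N\big\rangle\,ds .
\]
We will use $\|e_l\nabla_v\chi_{k,t,s}\|_{C^1}\le C\langle t\rangle^C|k|^2|l|$.

Let $\tau$ be the first time at which $\delta=N^{-1/3}$. The variables $\bar Z_i(s)$ are independent with law $f(s)$. Hence, for every $p$,
\[
\|\langle\psi,\bar\mu_N-f\rangle\|_{L^p}\le C_pN^{-1/2}\|\psi\|_\infty,\qquad
\|\langle\psi,\nu_s\rangle\one_{s\le\tau}\|_{L^p}\le C_pN^{-1/3}\|\psi\|_{C^1}.
\]
Take $p=12$. H\"older's inequality gives $\|\mathcal N\|_{p,t}\le C\langle t\rangle^C\M N^{-2/3}$, which is at most $CN^{-1/2}$ if $c_1$ is small. Proposition~\ref{prop:volterra} yields $\|u\|_{p,t}\le C\Lambda(t)^CN^{-1/2}$. By \eqref{dE} and \eqref{alek},
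\[
\|\delta(t\wedge\tau)\|_{L^{12}}\le C\Lambda(t)^CN^{-1/2}\le CN^{-5/12},
\]
again for small $c_1$. Markov's inequality gives $\mathbb P(\tau\le t)\le C/N$. Together with the deterministic bound on $\delta$, this proves \eqref{up1}.

Comparing $\mu_N$ with $\bar\mu_N$, we also have
\begin{equation}\label{VD}
\V_N(t)\le\frac CN+C\,\E|Z_1(t)-\bar Z_1(t)|^2 .
\end{equation}
So $\V_N(t)\le C\Lambda(t)^C/N$. Since $\E u^0=0$, the mean $\E u$ solves the Volterra equation with source $\E\mathcal N$. The Cauchy--Schwarz inequality gives
\[
|\E\mathcal N_k(t)|\le C\langle t\rangle^C|k|^2\Big(\M\sup_{s\le t}\V_N(s)+N^{-2}\Big).
\]
Proposition~\ref{prop:volterra} with $\tau=\infty$ then shows that $|\E u_k(t)|\le C|k|^2\Lambda(t)^C/N$. Taking expectations in \eqref{duhamel}, and treating its quadratic term in the same way, we obtain
\[
|\E\langle\psi,\nu_t\rangle|\le C\Lambda(t)^CN^{-1}\|\psi\|_{C^2}.
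\]
Finally, $\int\psi_1\otimes\dots\otimes\psi_m\,F_{N,m}=\E\prod_j\langle\psi_j,f+\nu_t\rangle+O(m^2/N)$. Expand the product. The terms linear in $\nu_t$ were just estimated, and the terms of higher order are bounded by $C_m\V_N(t)$. This proves \eqref{up2}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:lower} and~\ref{thm:coulomb}}\label{sec:lower}

Apply Proposition~\ref{prop:chain} with $n=\lceil\log N\rceil$. For large $N$, the family $h$ is supported in $|k|\le(\log N)^2\le R$. Set $Y_s=\langle\phi_s,\nu_s\rangle$. Then \eqref{dual} gives
\begin{equation}\label{Y}
\dot Y_s=\mathcal Q_s+\mathcal R_s,\qquad\int_0^T|\mathcal R_s|\,ds\le n^CN^{-2},\qquad Y_T=0,\qquad\E|Y_0|^2\ge\frac cN .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The variable $Y_0$ is an average of $N$ independent centered variables bounded by $n^C$. Hence $\E|Y_0|^4\le C(\E|Y_0|^2)^2$ for large $N$, and H\"older's inequality gives $\E|Y_0|\ge cN^{-1/2}$. On the other hand,
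\[
\E|\mathcal Q_s|\le\sum_{|l|\le R}|l|\,|w_l|\;\E\big[|u_l(s)|\,|\langle e_l\nabla_v\phi_s,\nu_s\rangle|\big]\le n^C\M\,\V_N(s).
\]
Integrating \eqref{Y} over $[0,T]$, we find
\begin{equation}\label{Vlow}
\sup_{s\le T}\V_N(s)\ge n^{-C}\M^{-1}N^{-1/2}.
\end{equation}
This is much larger than $1/N$, because $\M\le N^{1/4}$.

Expanding the square in the definition of $\V_N$ gives
\[
\V_N\le\frac4N+4\,\|F_{N,2}-f^{\otimes2}\|_{L^1},
\]
which proves the first assertion. The second follows from \eqref{Vlow}, \eqref{VD} and $|X_1-\bar X_1|(t)\le\int_0^t|V_1-\bar V_1|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coulomb}]
Put
\[
\alpha=\sup_{s\le T}\big(\|\mathcal C_{N,1}\|_*+\|\mathcal C_{N,2}\|_*\big),\qquad\beta=\sup_{s\le T}\|\mathcal C_{N,3}\|_* .
\]
We may assume that $\alpha\le1$ and $\beta<\infty$. Since $K\in L^1$ and $\rho$ is bounded, $\E|K(X_1-X_2)|$ is then bounded on $[0,T]$. This justifies the expectations below.

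Fix $s$. Let $H(z,z')=K(x-x')\cdot\nabla_v\phi_s(z)$. Denote by $H_1(z)$, $H_2(z')$ and $H_0$ its averages against $f(s)$ in $z'$, in $z$, and in both variables. All three are bounded by $n^C$. Set
\[
\tilde H=H-H_1-H_2+H_0,\qquad\tilde\phi=\phi_s-\langle\phi_s,f\rangle .
\]
Because $H$ vanishes on the diagonal,
\[
\mathcal Q_s=\frac1{N^2}\sum_{i\ne j}\tilde H(Z_i,Z_j)-\frac1{N^2}\sum_i(H_1+H_2)(Z_i)+\frac{H_0}N .
\]
The last two terms are $O(n^C/N)$. Multiply by $\overline{Y_s}=N^{-1}\sum_a\overline{\tilde\phi(Z_a)}$ and take expectations. There are three contributions.
\begin{itemize}
\item If $a,i,j$ are distinct, the test function $\overline{\tilde\phi}\otimes\tilde H$ is centered in each variable. Its integral against $F_{N,3}$ equals its integral against $\mathcal C_{N,3}$. These terms contribute at most $n^C\beta$.
\item The terms with $a\in\{i,j\}$ carry a factor $1/N$, and their test functions have zero integral against $f^{\otimes2}$. Since
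\[
F_{N,2}-f^{\otimes2}=\mathcal C_{N,2}+\mathcal C_{N,1}\otimes f+f\otimes\mathcal C_{N,1},
\]
they contribute at most $n^C\alpha/N$.
\item The $O(n^C/N)$ part of $\mathcal Q_s$ contributes at most $n^CN^{-1}\E|Y_s|$, and $\E|Y_s|^2\le n^C(N^{-1}+\alpha)$.
\end{itemize}
Now integrate $\frac d{ds}\E|Y_s|^2$ over $[0,T]$, using \eqref{Y} and $|Y_s|\le n^C$. We obtain
\[
\frac cN\le n^C\Big(\beta+\frac{\sqrt\alpha}N+N^{-3/2}\Big).
\]
For large $N$ this forces $\alpha+N\beta\ge n^{-C}$, as claimed.
\end{proof}

\appendix
\section{Estimates on the Mean-Field Characteristics}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Let $S_t(x,v)=(x+tv,v)$ and $\Psi_{t,s}=S_{-t}\circ\bar Z(t;s,\cdot)\circ S_s$. This is the flow of the vector field
\[
\big(-tE(t,x+tv),\ E(t,x+tv)\big).
\]
By (H2), that vector field is holomorphic for $|\operatorname{Im}z|<\lambda/2$ and bounded there by $C\eps\langle t\rangle e^{-\lambda t/2}$. For small $\eps_0$, trajectories starting in $|\operatorname{Im}z|<\lambda/3$ stay in this strip. Cauchy's estimates give, on $|\operatorname{Im}z|<\lambda/4$,
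\begin{equation}\label{Psi}
\|\Psi_{t,s}-\mathrm{id}\|_{C^2}\le C\eps\, e^{-\lambda s/4}\min(1,t-s),\qquad0\le s\le t\le\infty .
\end{equation}
This proves (a), and also the first part of (b) with $(X_\infty,V_\infty)=\Psi_{\infty,0}$.

For $\theta=(k,\xi)$ we have $\hat g_t(\theta)=\int e^{-i\theta\cdot\Psi_{t,0}(z)}f^0(z)\,dz$. If $\theta\ne0$, shift the contour to $z-i\lambda\theta/(8|\theta|)$. This is allowed because $f^0$ has uniformly bounded $L^1$ norms on the slices of its strip. On the shifted contour,
\[
|e^{-i\theta\cdot z}|=e^{-\lambda|\theta|/8},\qquad
|e^{-i\theta\cdot(\Psi_{t,0}(z)-z)}-1|\le C\eps|\theta|\,e^{C\eps|\theta|}.
\]
Together with (H2), this proves the rest of (b) with $\lambda_1=\lambda/32$.

For (c), change variables in \eqref{kernel} by $z=S_sz'$ with $z'=(x',v')$. Then $\nabla_v=\nabla_{v'}-s\nabla_{x'}$ and
\[
\bar X(t;s,z)=x'+tv'+b(z').
\]
By \eqref{Psi} and the inequality $\langle t\rangle\min(1,t-s)\le(2+s)(t-s)$, the remainder satisfies $\|b\|_{C^1}\le C\eps(t-s)e^{-\lambda s/8}$ on the strip. With $\theta=(k-l,kt-ls)$, we find
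\[
\Gamma_{kl}(t,s)=-w_l\int\Big((t-s)\,k\cdot l+l\cdot(\nabla_{v'}-s\nabla_{x'})(k\cdot b)\Big)\,e^{-i\theta\cdot z'-ik\cdot b(z')}\,g_s(z')\,dz' .
\]
The second term in the bracket is at most $C\eps e^{-cs}|k|\,|l|\,(t-s)$. Since $k(t-s)=(kt-ls)-s(k-l)$, we also have $|k\cdot b|\le C\eps e^{-cs}|\theta|$.

Substitute $z'=\Psi_{s,0}(z)$, so that $g_s(z')\,dz'=f^0(z)\,dz$. On $|\operatorname{Im}z|\le\lambda/8$, the phase differs from $\theta\cdot\Psi_{\infty,0}(z)$ by at most $C\eps e^{-cs}|\theta|$. The same contour shift as above then gives
\[
|\Gamma_{kl}-\Gamma_{kl}^{g_\infty}|\le C\eps\, e^{-cs}B_{kl}.
\]
Finally, (b) gives $|\Gamma^{g_\infty}_{kl}-\Gamma^M_{kl}|\le C\eps B_{kl}$, and (H1) gives $|\Gamma^M_{kl}|\le CB_{kl}$. The remaining two bounds in (c) follow.
\end{proof}

\end{document}
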